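\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.5cm, bottom=2.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\HZ}{\mathrm{HZ}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{fin}}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Gbb}{\mathbb{G}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
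\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Df}{\mathfrak{D}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\DMT}{DMT}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Beilinson's conjecture at $s=4$]{Beilinson's conjecture at $s=4$ for Hilbert modular surfaces\\ and special $L$-values of $K3$ surfaces of Picard rank 19}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak Beilinson conjecture at $s=4$ for the cuspidal motives of Hilbert modular surfaces that come from base change and contain a Hirzebruch-Zagier class over $\Qbb$. The real quadratic field and the level are arbitrary, and the regulator attached to a newform is a determinant of size two. The new motivic cohomology classes all come from one class on the universal abelian surface, and their regulators are Dirichlet series of totally real cycles. As an application, we obtain the regulator formula at $s=4$ for three $K3$ surfaces of Picard rank 19.
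\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Since the work of Deninger \cite{Den97}, identities between Mahler measures and $L$-values have been understood as consequences of Beilinson's conjectures \cite{Bei85}. For exact polynomials in four variables, Trieu \cite{Tri24} showed, under a conjecture of Goncharov and some geometric conditions, that the Mahler measure is governed by the regulator map
\begin{equation}\label{reg34}
\reg : H^3_\Mcal(X,\Qbb(4)) \to H^3_\Dcal(X_\Rbb,\Rbb(4)) \simeq H^2(X(\Cbb),\Rbb(3))^+
\end{equation}
of a smooth projective surface $X$ over $\Qbb$. The passage to $L$-values then rests on Beilinson's conjecture for $h^2(X)$ at $s=4$. For a direct factor of $h^2(X)$, the \textit{weak} form of this conjecture asks for motivic classes whose regulators form a basis of the corresponding part of the target. Their determinant, taken with respect to $H^2(X(\Cbb),\Qbb(3))^+$, should be the leading coefficient of the $L$-function at $s=-1$.

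The surfaces considered in \cite{Tri24} are singular $K3$ surfaces. Their transcendental $L$-functions belong to Hecke characters of imaginary quadratic fields, for which the weak conjecture is a theorem of Deninger \cite{Den89}. Much less is available without complex multiplication. For Hilbert modular surfaces, Ramakrishnan \cite{Ram87} treated the near-central point $s=2$ by means of modular units on Hirzebruch-Zagier curves. Kings \cite{Kin98} extended this to forms of higher weight, at points where the $L$-function has a simple zero. These constructions do not reach \eqref{reg34}, where the $L$-function of each newform has a double zero. The lack of motivic classes when the order of vanishing is two is discussed in \cite{ABH26}.

In this article, we construct the required classes for base change forms. Let $F$ be a real quadratic field of discriminant $D$, and let $\chi$ be its quadratic character. Let $f$ be a newform of weight 2, of any level and any character $\varepsilon$. Let $\mu$ be a finite order Hecke character of $F$ whose restriction to the id\`eles of $\Qbb$ is $\chi\varepsilon^{-1}$. Such a $\mu$ always exists, since $\chi\varepsilon^{-1}$ is even. Denote by $f_F$ the base change of $f$, and put $\Pi=f_F\otimes\mu$. The Asai $L$-function of $\Pi$, in the motivic normalization, factors as
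\begin{equation}\label{asai}
L(\As\Pi,s)=\zeta(s-1)\,L_{f,\chi}(s),\qquad L_{f,\chi}(s):=L(\Ad f\otimes\chi,s-1)=L(\Sym^2f\otimes\chi\varepsilon^{-1},s).
\end{equation}

Let $S$ be a Hilbert modular surface of neat level $K$ with $\Pi^K\neq0$, and let $\bar S$ be a toroidal compactification over $\Qbb$. Let $k$ be the field of rationality of $\Pi$, and $M\subset H^2(\bar S(\Cbb),k)$ the $\Pi$-isotypic part. Denote by $M^-$ its anti-invariant part under complex conjugation, and by $M_\HZ\subset M^-$ the span of the $\Pi$-components of the Hirzebruch-Zagier cycles. The partial conjugation $(z_1,z_2)\mapsto(z_1,\bar z_2)$ induces an involution $z\mapsto z^\flat$ of $M$. We view $L'_{f,\chi}(-1)$ as an element of $k\otimes\Rbb$, whose components are the values for the conjugates of $\Pi$.

\begin{thm}\label{main}
We have $M^-=M_\HZ\oplus M_\HZ^\flat$. For every $z\in M_\HZ$, there are classes $\xi,\xi^\flat\in H^3_\Mcal(\bar S,\Qbb(4))\otimes k$ such that
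\begin{equation}\label{maineq}
\reg(\xi)=(2\pi i)^3\,\zeta'(-2)\cdot z,\qquad \reg(\xi^\flat)=(2\pi i)^3\,L'_{f,\chi}(-1)\cdot z^\flat .
\end{equation}
Consequently, the weak Beilinson conjecture holds for $M$ at $s=4$.
\end{thm}

The class $\xi$ comes from $K_5(\Qbb)$, as in the treatment of the algebraic part in \cite{Tri24}. The substance of the theorem is the class $\xi^\flat$, whose regulator has Hodge type $(2,0)+(0,2)$. Some Hilbert modular surfaces are birational to $K3$ surfaces. This gives the formula conjectured in \cite[Section 2.2]{Tri24} for singular $K3$ surfaces, now for surfaces without complex multiplication and for one motivic class.

\begin{thm}\label{k3}
Let $D\in\{29,37,41\}$, and let $X/\Qbb$ be the minimal model of the Hilbert modular surface of level one for $\Qbb(\sqrt D)$. Then $X$ is a $K3$ surface of geometric Picard rank 19, and $H_2(X(\Cbb),\Qbb)^-_\tr$ has dimension one. If $\gamma$ is a generator, there is a class $\xi\in H^3_\Mcal(X,\Qbb(4))_\tr$ such that
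$$\frac1{(2\pi i)^3}\left<\gamma,\reg(\xi)\right>=L'(h^2_\tr(X),-1)\neq0 .$$
\end{thm}

Both theorems are unconditional. They fall short of the full conjecture, because we give no upper bound for the dimension of motivic cohomology. Such a bound would be needed to deduce Mahler measure identities. Our method also does not apply to Hilbert modular forms that are not twists of base changes.

The proof has three steps. We first show that the universal abelian surface of level one has a mixed Tate motive. By Borel's theorem, the Siegel Eisenstein series of weight 4 then lifts to motivic cohomology. Next, we pull this class back along all the modular maps from Hilbert modular surfaces to the moduli space of abelian surfaces. Although the class has level one, these maps reach every level. Finally, we write the regulator as a Dirichlet series of totally real cycles, and sum it with Hecke operators.

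The idea of obtaining extensions of adjoint motives by restricting a Siegel Eisenstein class to a modular divisor is due to Sangiovanni Vincentelli and Skinner \cite{SS}, who use it in \'etale cohomology for products of modular curves. Its analytic source is Garrett's pullback formula \cite{Gar84}. The factorization \eqref{asai} is used to construct $p$-adic classes for adjoint motives in \cite{LZ23}. Our use of totally real cycles follows Oda \cite{Oda82} and Kudla-Millson \cite{KM88}.

Section \ref{siegel} constructs the Eisenstein class and computes its regulator. Section \ref{hilbert} contains the proof of Theorem \ref{main}, and Section \ref{application} that of Theorem \ref{k3}.

\section{The Siegel Eisenstein series and motivic cohomology}\label{siegel}

The aim of this section is to lift the Eisenstein series of weight 4 and genus 2 to motivic cohomology (Theorem \ref{eis}), and to represent its regulator by an explicit series (Proposition \ref{eisreg}).

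\subsection{Deligne-Beilinson cohomology and mixed Tate motives}
Let $Y$ be a smooth variety of dimension $d$ over $\Qbb$. For $j>d$, we have
$$H^n_\Dcal(Y_\Rbb,\Rbb(j))\simeq H^{n-1}(Y(\Cbb),\Rbb(j-1))^+.$$
In this range, the regulator takes pull-backs, proper push-forwards, residues and products with algebraic cycles to the same operations in singular cohomology. The regulator of a class in $H^d_\Mcal(Y,\Qbb(d))$ is represented on $Y(\Cbb)$ by a pair
\begin{equation}\label{pair}
\big((2\pi i)^d\omega,\ (2\pi i)^d\,i\eta\big),\qquad d\eta=\Im\omega .
\end{equation}
Here $\eta$ is a real smooth $(d-1)$-form, and $\omega$ is a holomorphic $d$-form with rational periods such that $(2\pi i)^d\omega$ represents the Betti realization. See \cite{Bei85} and \cite{Jan88} for these facts.

Let $k_0$ be a number field. Denote by $\DMT$ the thick subcategory of $\DM_{\mathrm{gm}}(k_0,\Qbb)$ generated by the objects $\Qbb(n)$. We say that a variety is \textit{Tate} if its motive with compact support $M^c$ lies in $\DMT$. For a smooth variety, one may equivalently use the ordinary motive, by duality. We use the following standard rules (see \cite{Voe00}).
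\begin{itemize}
\item If two among a variety, a closed subvariety and its complement are Tate, then so is the third.
\item Products of Tate varieties are Tate, and so are quotients of smooth quasi-projective Tate varieties by finite groups.
\item A finite morphism that is bijective on geometric points induces an isomorphism on $M^c$.
\end{itemize}
By Borel's theorem \cite{Bor74}, $\DMT$ has a $t$-structure whose heart has cohomological dimension one, and on which the Betti realization is exact and faithful (see \cite{Lev93} and \cite[Sections 1--2]{DG05}). In particular, let a finite group $\Gamma$ act on a smooth variety $Y$, with $M(Y)^\Gamma\in\DMT$. Denote by $h^n$ the object of the heart that realizes to $H^n(Y(\Cbb),\Qbb)^\Gamma$. Then
\begin{equation}\label{surj}
H^n_\Mcal(Y,\Qbb(j))^\Gamma\to\Hom(\Qbb(0),h^n(j))\quad\text{is surjective.}
\end{equation}

\begin{lm}\label{frames}
Let a finite group $\Gamma$ act on a smooth variety $Y$. Let $P\to Y$ be the frame bundle of an equivariant vector bundle of rank 2. If $M(P)^\Gamma\in\DMT$, then $M(Y)^\Gamma\in\DMT$.
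\end{lm}
\begin{proof}
Let $Y'$ be the complement of the zero section in an equivariant bundle of rank $r\geq 1$. We have the Gysin triangle
$$M(Y')^\Gamma\to M(Y)^\Gamma\xrightarrow{c_r}M(Y)^\Gamma(r)[2r].$$
If $M(Y')^\Gamma\in\DMT$, then $c_r$ is invertible in the quotient category $\DM_{\mathrm{gm}}/\DMT$. As a power of $c_r$ is zero, $M(Y)^\Gamma$ vanishes in the quotient, and so lies in $\DMT$. The map $P\to Y$ is the composition of an $\Abb^1$-bundle with two maps of this kind: choose the first vector of the frame, and then the second vector modulo the first.
\end{proof}

\subsection{The motive of the universal abelian surface}
Let $d\geq0$ be even and $s,t\in\{0,*,\square\}$. Denote by $P_d(s,t)$ the variety of nonzero binary forms of degree $d$ whose first coefficient is of type $s$ and whose last coefficient is of type $t$. Type $0$ means zero, type $*$ means nonzero, and type $\square$ means nonzero and equipped with a square root. Let $B_d(s,t)\subset P_d(s,t)$ be the open subset of squarefree forms. The next proof adapts the sieve used to count hyperelliptic curves over finite fields (see \cite{Ber09}).

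\begin{lm}\label{binary}
The varieties $B_d(s,t)$ are Tate.
\end{lm}
\begin{proof}
For $d\geq2$, the variety $P_d(s,t)$ is a product of an affine space and a split torus, or an affine space minus a point. For $d=0$, it consists of at most two copies of $\Gbb_m$. Hence it is Tate.

Every nonzero form can be written as $gh^2$, where $g$ is squarefree and $h$ is unique up to a scalar. The map $\Pbb^{d-2e}\times\Pbb^e\to\Pbb^d$, $(g,h)\mapsto gh^2$, is finite, and it is bijective over the locally closed subset where $\deg h=e$. Normalize $h$ so that its first nonzero coefficient is 1. Stratify $\Pbb^e$ by the position of that coefficient and by the vanishing of the last coefficient. Each stratum has the form $\Abb^j$ or $\Abb^j\times\Gbb_m$.

Consider one of the two extreme coefficients. If it is nonzero for $h$, then the condition on $gh^2$ is equivalent to the same condition on $g$. If it is zero for $h$, then the type must be $0$, and there is no condition on $g$. Thus, up to finite bijective morphisms, $P_d(s,t)\setminus B_d(s,t)$ is stratified by products of Tate varieties with varieties $B_{d-2e}(s',t')$, where $e\geq1$. We conclude by induction on $d$.
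\end{proof}

Let $\Acal_2$ be the moduli stack of principally polarized abelian surfaces over $\Qbb$. Let $\Xcal$ be the universal abelian surface with full level 3 structure. It is a smooth quasi-projective variety of dimension 5 over $\Qbb$. The group $\Gamma_3=\GSp_4(\Fbb_3)$ acts on it, and $[\Xcal/\Gamma_3]$ is the universal abelian surface over $\Acal_2$.

\begin{prop}\label{tate}
Over $k_0=\Qbb(\sqrt{-3})$, the motive $M(\Xcal)^{\Gamma_3}$ lies in $\DMT$.
\end{prop}
\begin{proof}
The part of $\Xcal$ over the products of elliptic curves is a disjoint union of copies of $E_3\times E_3$, where $E_3$ is the universal elliptic curve of level 3. By the Hesse pencil, $E_3$ is the plane blown up in nine $k_0$-points, minus four triangles of $k_0$-lines. Hence this part is Tate.

The complement lies over the moduli stack of curves of genus 2. We apply Lemma \ref{frames} to the Hodge bundle. A curve of genus 2 with a basis of differentials is uniquely isomorphic to $(y^2=g(x,1),\,dx/y,\,x\,dx/y)$, for a unique squarefree binary sextic $g$. Let $B$ be the space of these sextics, $C\to B$ the universal curve and $J\to B$ its Jacobian. The quotient of the frame bundle by $\Gamma_3$ is $J$, so it suffices to prove that $J$ is Tate.

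The variety $B$ is Tate by Lemma \ref{binary}. Let $R\subset C$ be the Weierstrass locus. Let $U\subset C\times_BC$ be the locus of pairs with distinct images in $\Pbb^1$. The maps $R\to\Pbb^1$, $C\to\Pbb^1$ and $U\to(\Pbb^1)^2\setminus\Delta$ are $\GL_2$-equivariant with homogeneous base. Each base has a stratification by copies of a point, $\Abb^1$ and $\Abb^1\times\Gbb_m$ over which the orbit map has a section. The three maps are therefore trivial over these strata. Their fibers over $\infty$ and $(\infty,0)$ are stratified by varieties $B_6(s,t)$. Hence $R$, $C$ and $U$ are Tate.

The complement of $U$ in $C\times_BC$ is stratified by $C$ and $C\setminus R$. So $C\times_BC$ is Tate, and so is $\Sym^2_BC$. Finally, the Abel-Jacobi map $\Sym^2_BC\to J$ contracts $\Pbb^1\times B$ to the zero section and is an isomorphism elsewhere. Therefore $J$ is Tate.
\end{proof}

Denote by $\mathbb V_{1,1}$ the local system on $\Acal_2$ given by the primitive $H^2$ of the fibers. By \cite[Theorem 2.1]{Pet15} and Poincar\'e duality, we have
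\begin{equation}\label{petersen}
H^3(\Acal_{2,\bar\Qbb},\mathbb V_{1,1})\simeq\Qbb_\ell(-5),\qquad H^i(\Acal_{2,\bar\Qbb},\mathbb V_{1,1})=0\quad\text{for }i\neq3 .
\end{equation}
Let $E_4(\tau)=\sum_{(c,d)}\det(c\tau+d)^{-4}$ be the Siegel Eisenstein series of weight 4, with constant term 1. We write the fiber of $\Xcal$ at $\tau$ as $\Cbb^2/(\Zbb^2+\tau\Zbb^2)$, with coordinates $w_1,w_2$. We put $d\tau=d\tau_{11}\wedge d\tau_{12}\wedge d\tau_{22}$.

\begin{thm}\label{eis}
There is a class $\Ecal\in H^5_\Mcal(\Xcal,\Qbb(5))^{\Gamma_3}$ whose holomorphic form in \eqref{pair} is
$$\omega=E_4(\tau)\,d\tau\wedge dw_1\wedge dw_2 .$$
\end{thm}
\begin{proof}
The stack $\Acal_2$ has no rational cohomology in odd degrees. The odd cohomology of the fibers does not contribute to the Leray spectral sequence, because $-1$ acts on it by $-1$. Hence \eqref{petersen} gives $H^5(\Xcal_{\bar\Qbb},\Qbb_\ell)^{\Gamma_3}\simeq\Qbb_\ell(-5)$. Over $k_0$, we therefore have $h^5=\Qbb(-5)$. By Proposition \ref{tate} and \eqref{surj}, there is an invariant motivic class over $k_0$ with nonzero realization. The Galois group of $\Qbb$ fixes this realization, so the trace of the class to $\Qbb$ also has nonzero realization.

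Its holomorphic form is $\Phi(\tau)\,d\tau\wedge dw_1\wedge dw_2$, where $\Phi\neq0$ is a modular form of weight 4 for $\Sp_4(\Zbb)$. By \cite{Igu62}, $\Phi=cE_4$ for some $c\neq0$. The period over the torus where $\Im\tau$ is fixed and $w$ is real equals $\pm27c$. Hence $c\in\Qbb^\times$, and we divide by $c$.
\end{proof}

\subsection{The regulator of the Eisenstein class}\label{orth}
Fix a symplectic space of dimension 4 over $\Qbb$ with a self-dual lattice, and let $\tilde G=\GSp_4$ be its group of similitudes. Let $V$ be the space of self-adjoint endomorphisms of trace zero, and $L\subset V$ the lattice of integral ones. The formula $Q(x)=x^2$ defines a quadratic form on $V$. In a suitable basis of $L$, it is $x_1^2+x_2x_3+x_4x_5$. In particular, it has signature $(3,2)$ and square determinant. We normalize the bilinear form by $(x,x)=Q(x)$. The group $\tilde G$ acts by conjugation, through a surjection onto $\SO(V)$. The polarization identifies the Betti local system $\mathbb V_{1,1}$ with the one attached to $V$.

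The map $\tau\mapsto Z(\tau)=[dw_1\wedge dw_2]$ identifies the Siegel upper half-space with one of the two components of
$$\Df=\{Z\in\Pbb(V_\Cbb):Q(Z)=0,\ (Z,\bar Z)<0\}.$$
A point of $\Df$ is the same as an oriented negative plane $\left<\Re Z,\Im Z\right>$ in $V_\Rbb$. Changing the sign of $Q$ on this plane gives a Euclidean norm $|\cdot|_Z$.

Fix an orientation of $V_\Rbb$. Let $\ell\in V_\Rbb$ be a nonzero isotropic vector, and choose an isotropic vector $\ell'$ with $(\ell,\ell')=1$. The isotropic vectors $Z\in V_\Cbb$ with $(\ell,Z)=1$ are
\begin{equation}\label{chart}
Z=\ell'+z-\tfrac12Q(z)\,\ell,\qquad z\in\left<\ell,\ell'\right>^\perp\otimes\Cbb .
\end{equation}
In this chart, $\Df$ is given by $Q(\Im z)<0$. Let $d^3z$ be the metric volume form of $\left<\ell,\ell'\right>^\perp$, for the orientation that completes $(\ell,\ell')$ to that of $V_\Rbb$.

\begin{definition}
Put $h(t,z)=\Re z+it\Im z$ for $t\in[-1,1]$. On the chart \eqref{chart}, we define the $V_\Cbb$-valued forms
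\begin{equation}\label{etal}
\omega_\ell=Z\,d^3z,\qquad \eta_\ell=\frac1{2i}\int_{-1}^1\iota_{\partial/\partial t}(h^*\omega_\ell)\,dt .
\end{equation}
\end{definition}

A change of $\ell'$ changes the coordinate $z\in(\ell^\perp/\ell)\otimes\Cbb$ by a real translation, so these forms depend only on $\ell$. They are equivariant under $\SO(V_\Rbb)$, and homogeneous of degree $-4$ in $\ell$. The form $\omega_\ell$ is closed and has real polynomial coefficients, and $h(-t,z)=\overline{h(t,z)}$. Hence $\eta_\ell$ is real, and the homotopy formula gives
\begin{equation}\label{deta}
d\eta_\ell=\Im\omega_\ell .
\end{equation}
By equivariance and homogeneity, the norm of $\eta_\ell$ at $Z\in\Df$ is $O(|\ell|_Z^{-4})$, uniformly in $Z$ and $\ell$. The same holds for its covariant derivatives. The sum of $|\ell|_Z^{-4}$ over the primitive isotropic $\ell\in L$ converges locally uniformly, since this is the absolute convergence of $E_4$.

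A local flat section $u$ of $V_\Rbb$ defines a closed 2-form $\tilde u$ on $\Xcal(\Cbb)$, which is constant in the real coordinates given by the period lattice. For a form $\beta$ on $\Xcal(\Cbb)$, we define a $V_\Cbb$-valued form $I\beta$ on the base by letting $(I\beta,u)$ be the fiber integral of $\beta\wedge\tilde u$. The operator $I$ is real, commutes with $d$, and lowers the degree by 2. Let $(\omega,\eta)$ be a $\Gamma_3$-invariant pair that represents $\reg(\Ecal)$ as in \eqref{pair}.

\begin{prop}\label{eisreg}
There is $q\in\Qbb^\times$ such that $I\eta-q\sum_\ell\eta_\ell$ is the differential of an $\Sp_4(\Zbb)$-equivariant $V_\Rbb$-valued form. Here $\ell$ runs over the primitive isotropic vectors of $L$, up to sign.
\end{prop}
\begin{proof}
The form $I\omega$ is a nonzero rational multiple of $E_4(\tau)Z(\tau)\,d\tau$. In a rational basis of $V$, the coordinates of $Z(\tau)$ are $1,\tau_{11},\tau_{12},\tau_{22},\det\tau$. Let $\ell_\infty\in L$ be the primitive isotropic vector of the standard cusp. Then $(\ell_\infty,Z(\tau))$ is a rational constant, and $\tau\mapsto z$ is a rational affine isomorphism. As $Q$ has square determinant, $Z(\tau)\,d\tau$ is a rational multiple of $\omega_{\ell_\infty}$.

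The isotropic lines of $V$ correspond to the rational Lagrangian planes, which form one orbit under $\Sp_4(\Zbb)$. The definition of $E_4$ therefore gives $I\omega=q\sum_\ell\omega_\ell$ with $q\in\Qbb^\times$. By \eqref{deta}, the equivariant form $I\eta-q\sum_\ell\eta_\ell$ is closed. It is exact because $H^2(\Sp_4(\Zbb),V_\Rbb)=0$, by \eqref{petersen}.
\end{proof}

\section{Hilbert modular surfaces and special $L$-values}\label{hilbert}

We now prove Theorem \ref{main}. Section \ref{hms} collects what we need about cohomology and $L$-functions. The motivic classes are defined in Section \ref{classes}, and their regulators are computed in Sections \ref{real} and \ref{euler}.

\subsection{Cohomology of Hilbert modular surfaces}\label{hms}
Let $G=\operatorname{Res}_{F/\Qbb}\GL_2$, let $\Af$ be the ring of finite ad\`eles of $\Qbb$, and put $\Hcal^\pm=\Cbb\setminus\Rbb$. For a neat compact open subgroup $K\subset G(\Af)$, let $S$ be the canonical model over $\Qbb$ of
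$$S(\Cbb)=G(\Qbb)\backslash(\Hcal^\pm)^2\times G(\Af)/K .$$
We choose a smooth projective toroidal compactification $\bar S$ over $\Qbb$ whose boundary consists of cycles of smooth rational curves. Their intersection matrix is negative definite. For $g\in G(\Af)$, the \textit{Hirzebruch-Zagier cycle} $T(g)$ is the direct image of the modular curve
$$\GL_2(\Qbb)\backslash\Hcal^\pm\times\GL_2(\Af)/(\GL_2(\Af)\cap gKg^{-1})\to S(\Cbb),\qquad[z,h]\mapsto[(z,z),hg].$$
It is defined over $\Qbb$. Let $c_1,c_2$ be the involutions of $S(\Cbb)$ that conjugate $z_1$ and $z_2$, respectively. They commute with the Hecke operators, and $c_1c_2$ is the complex conjugation of $S$. We put $z^\flat=c_2^*z$.

Let $\Pi=f_F\otimes\mu$ be as in the introduction, in the unitary normalization. Let $m>0$ be the dimension of the $K$-invariants of its finite part. We use the following results of Harder, Langlands and Rapoport \cite{HLR86}; see also \cite[Chapter XI]{vdG88}.
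\begin{enumerate}
\item[(H1)] The generalized eigenspace $M\subset H^2(S(\Cbb),k)$ of the Hecke eigenvalues of $\Pi$ has dimension $4m$ and is represented by cusp forms. At each embedding of $k$, it is the sum of four irreducible Hecke modules, of types $dz_1dz_2$, $dz_1d\bar z_2$, $d\bar z_1dz_2$ and $d\bar z_1d\bar z_2$. At almost all primes, its local $L$-factor is that of $L(\As\Pi,s)^m$.
\item[(H2)] If $L(\As\Pi,s)$ has a pole at $s=2$, then at some level a cycle $T(g)$ has a nonzero $\Pi$-component.
\end{enumerate}
Let $e_\Pi$ be a $k$-linear combination of Hecke correspondences that acts on $H^2(S(\Cbb),k)$ as the projector onto $M$. We define $M_\HZ$ as the span of the classes $e_\Pi[T(g)]$. The orthogonal complement of the boundary curves in $H^2(\bar S(\Cbb),k)$ maps isomorphically onto the interior cohomology of $S$. In this way we view $M$ inside $H^2(\bar S(\Cbb),k)$.

\begin{lm}\label{decomp}
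We have $M^-=M_\HZ\oplus M_\HZ^\flat$, and both summands have dimension $m$.
\end{lm}
\begin{proof}
The value $L(\Ad f\otimes\chi,1)$ is nonzero, so \eqref{asai} has a pole at $s=2$. As the level varies, the spaces $M_\HZ$ form a $G(\Af)$-module, which is nonzero by (H2). Taking $K$-invariants, we get $\dim M_\HZ\geq m$. These classes have type $(1,1)$. They lie in $M^-$ because the cycles are defined over $\Qbb$. Hence $M_\HZ^\flat$ lies in $M^-$ and has type $(2,0)+(0,2)$, so the sum is direct. Finally, $c_1c_2$ permutes the four summands in (H1) without fixed points, so $\dim M^-=2m$.
\end{proof}

\begin{lm}\label{extend}
For every $\xi\in H^3_\Mcal(S,\Qbb(4))$, there is $\bar\xi\in H^3_\Mcal(\bar S,\Qbb(4))\otimes k$ with $\reg(\bar\xi)=e_\Pi\,\reg(\xi)$.
\end{lm}
\begin{proof}
Let $\partial$ be the boundary and $\partial^\circ$ its smooth locus. The obstruction to extending $e_\Pi\xi$ lies in the motivic cohomology with supports $H^4_{\Mcal,\partial}(\bar S,\Qbb(4))\otimes k$. For a number field $k'$, we have $H^0_\Mcal(k',\Qbb(2))=0$. So this group injects into $H^2_\Mcal(\partial^\circ,\Qbb(3))\otimes k$.

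Over some number field $k'$, the curve $\partial^\circ$ is a disjoint union of copies of $\Gbb_m$. We have $H^2_\Mcal(\Gbb_{m,k'},\Qbb(3))\simeq K_3(k')\otimes\Qbb$, and the regulator is injective on this group by Borel's theorem. The regulator of $e_\Pi\xi$ extends to $\bar S(\Cbb)$, so its residues vanish. Hence $e_\Pi\xi$ extends to $\bar S$.

Let $\partial_i$ be the boundary curves, and $\partial_i^\vee$ the dual basis of their span for the intersection pairing. The correspondence $\Delta-\sum_i\partial_i\times\partial_i^\vee$ is defined over $\Qbb$. Applying it to any extension of $e_\Pi\xi$ gives $\bar\xi$.
\end{proof}

\begin{lm}\label{fe}
There is $r\in\Qbb^\times$, the same for all conjugates of $f$, such that
$$L'_{f,\chi}(-1)=r\sqrt D\,\pi^{-8}L_{f,\chi}(4)\neq0 .$$
\end{lm}
\begin{proof}
Let $N$ be the conductor of $\Ad f\otimes\chi$. It is invariant under conjugation of $f$. By \cite{GJ78}, the function $\Lambda(s)=N^{s/2}\Gamma_\Rbb(s)\Gamma_\Cbb(s)L_{f,\chi}(s)$ satisfies $\Lambda(s)=w\Lambda(3-s)$ with $w=\pm1$.

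The adjoint lift of a cuspidal representation of $\GL_2$ over a number field has root number 1, by the formula $\epsilon(\frac12,\pi_v\times\pi_v^\vee)=\omega_{\pi_v}(-1)$ of \cite{BH99}. Its conductor is a square. This is immediate at principal series and special places, and follows from \cite{Ser71} at supercuspidal places. Now $L(\Ad f,s)L(\Ad f\otimes\chi,s)=L(\Ad f_F,s)$, so $w=1$ and $N$ is $D^3$ times a rational square. Comparing $\Lambda(4)$ with $\Lambda(-1)$ gives
$$L'_{f,\chi}(-1)=\tfrac3{32}N^{5/2}\pi^{-8}L_{f,\chi}(4).$$
The Euler product converges absolutely at $s=4$, so this value is nonzero.
\end{proof}

\subsection{Construction of the motivic classes}\label{classes}
In Section \ref{orth}, we take the symplectic space $F^2$, with the form $\operatorname{Tr}_{F/\Qbb}\circ\det$ and the self-dual lattice $\Ocal_F\oplus D^{-1/2}\Ocal_F$. Let $v\in V$ be multiplication by $\sqrt D$, so that $Q(v)=D$. The space $W=v^\perp$ has signature $(2,2)$ and determinant $D$ modulo squares. The stabilizer of $v$ in $\tilde G$ is
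$$G^*=\{g\in G:\det g\in\Gbb_m\}=\operatorname{GSpin}(W).$$
The domain $\Df_W=\Df\cap\Pbb(W_\Cbb)$ is the union of the two components of $(\Hcal^\pm)^2$ where $\Im z_1\Im z_2>0$. For a neat subgroup $K^*\subset G^*(\Af)$, let $S^*$ be the canonical model over $\Qbb$ of $G^*(\Qbb)\backslash\Df_W\times G^*(\Af)/K^*$.

Let $g\in\tilde G(\Af)$, and suppose that $g^{-1}K^*g\subset\tilde G(\hat\Zbb)$. The map $[Z,h]\mapsto[Z,hg]$ from $S^*$ to $\Acal_2$ is defined over $\Qbb$. It gives a principally polarized abelian scheme $\varpi:B_g\to S^*$, on which $F$ acts up to isogeny. The symmetric endomorphism $v$ defines a class $c_v\in\operatorname{Pic}(B_g)\otimes\Qbb$. It is symmetric and trivial along the zero section, and its Betti class is $2\pi i\,\tilde v$. As $\Ecal$ is $\Gamma_3$-invariant, it pulls back to a class $\Ecal_g$ on $B_g$.

\begin{definition}
We set $\xi_g=\varpi_*(\Ecal_g\cup c_v)\in H^3_\Mcal(S^*,\Qbb(4))$.
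\end{definition}

For a prime $p$, let $I_p$ be the space of locally constant $\Qbb$-valued functions $\phi$ on the nonzero isotropic vectors of $V\otimes\Qbb_p$ such that $\phi(t\ell)=|t|_p^{-4}\phi(\ell)$. It contains $\phi_p^0=\|\cdot\|_p^{-4}$, where $\|\cdot\|_p$ is the norm with unit ball $L\otimes\Zbb_p$. Put $\phi^0=\bigotimes_p\phi^0_p$. For $\phi$ in the restricted tensor product of the $I_p$, we define a 2-form on $\Df_W\times G^*(\Af)$ by
\begin{equation}\label{Rphi}
R(\phi)(Z,h)=\sum_{\Qbb\ell}\phi(h^{-1}\ell)\,(\eta_\ell,v)|_{\Df_W}.
\end{equation}
The sum runs over the isotropic lines of $V$. By the product formula, each term is independent of the generator $\ell$.

\begin{lm}\label{xig}
The class $\reg(\xi_g)$ is represented by $\pm2\pi q\,(2\pi i)^3R(g\phi^0)$, with a sign independent of $g$.
\end{lm}
\begin{proof}
Since $\dim B_g=4$, the form $\omega$ pulls back to zero. So $\reg(\Ecal_g)\in H^4(B_g(\Cbb),\Rbb(4))$ is the class of the pull-back of $(2\pi i)^5i\eta$. The product with $c_v$ multiplies it by $2\pi i\,\tilde v$, and $\varpi_*$ is $(2\pi i)^{-2}$ times the fiber integral. Up to a universal sign, we obtain $2\pi(2\pi i)^3(I\eta,v)$. The section $v$ is flat, so Proposition \ref{eisreg} allows us to replace $I\eta$ by $q\sum_\ell\eta_\ell$. In adelic coordinates on $\Acal_2$, this sum is $\sum_{\Qbb\ell}\phi^0(h^{-1}\ell)\eta_\ell$. It remains to replace $h$ by $hg$.
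\end{proof}

The next lemma is the reason why a single class of level one is enough.

\begin{lm}\label{generate}
The space $I_p$ is spanned by the $\tilde G(\Qbb_p)$-translates of $\phi^0_p$.
\end{lm}
\begin{proof}
Write $L\otimes\Zbb_p=\Zbb_pe\oplus\Zbb_pe'\oplus U$, with $Q(ae+a'e'+u)=aa'+Q(u)$. Functions $\psi$ on the isotropic cone that are homogeneous of degree $-3$ have the invariant integral
$$\int_{U\otimes\Qbb_p}\psi(e+u-Q(u)e')\,du .$$
It identifies the smooth dual of the admissible representation $I_p$ with the locally constant functions of degree $1$.

Suppose that the lemma is false. Then there is a function $\phi'\neq0$ of degree 1 that is orthogonal to all translates of $\phi_p^0$. After translating $\phi'$, we may assume that $\phi'(e)\neq0$. Let $g_n^{-1}$ multiply $e$ by $p^n$ and $e'$ by $p^{-n}$, and fix $U$. Put $\nu(u)=\max(1,\|u\|_p,|Q(u)|_p)$. After the substitution $u\mapsto p^nu$, the orthogonality of $\phi'$ and $g_n\phi_p^0$ reads
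$$\int\phi'\big(e+p^nu-p^{2n}Q(u)e'\big)\,\nu(u)^{-4}\,du=0 .$$
For $n\geq0$, the integrand is bounded by a fixed multiple of the integrable function $\nu^{-3}$. Letting $n\to\infty$, we get $\phi'(e)\int\nu^{-4}=0$, which is a contradiction.
\end{proof}

\subsection{Totally real cycles}\label{real}
Consider the affine quadric $\Omega=\{x\in W:Q(x)=-D\}$. The map $x\mapsto v+x$ identifies $\Omega$ with the set of isotropic lines of $V$ that are not contained in $W$. For $x\in\Omega(\Rbb)$, we set
$$\theta_x=(\eta_{v+x},v)|_{\Df_W}.$$
This form is closed by \eqref{deta}, since a holomorphic 3-form vanishes on a surface. It is equivariant under $G^*(\Rbb)$, and its norm at $Z$ is $O(|x|_Z^{-4})$.

Denote by $a\mapsto a'$ the conjugation of $F$. The map $\kappa(a,b)=(-a',b')$ is a skew-adjoint involution of $F^2$ that anticommutes with $v$. Hence $x_0=v\kappa$ is a point of $\Omega(\Qbb)$. Its stabilizer in $G^*$ is
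$$H=\delta\,\GL_{2,\Qbb}\,\delta^{-1},\qquad\delta=\operatorname{diag}(\sqrt D,1)\in G(\Qbb).$$
By Witt's theorem, $G^*(\Qbb)$ acts transitively on $\Omega(\Qbb)$, and $G^*(\Af)$ acts transitively on $\Omega(\Af)$.

Let $\Df_0\subset\Df_W$ be the set of oriented negative planes that contain $x_0$. It is a totally geodesic orbit of $H(\Rbb)$, and we have
\begin{equation}\label{D0}
\Df_0=\{\delta\cdot(z,\bar z):z\in\Hcal^\pm\}.
\end{equation}
Indeed, each side is the set of points of $\Df_W$ that are fixed by a circle subgroup of $H(\Rbb)$. Let $\operatorname{pr}:\Df_W\to\Df_0$ be the nearest point projection.

\begin{lm}\label{ball}
The integral of $\theta_{x_0}$ over a fiber of $\operatorname{pr}$ is $\pm\dfrac{2\pi}{15D^{3/2}}$.
\end{lm}
\begin{proof}
Put $\hat v=v/\sqrt D$ and $\hat x=x_0/\sqrt D$. We use the chart \eqref{chart} with $\ell=\hat v+\hat x$ and $\ell'=(\hat v-\hat x)/2$. By homogeneity, $\theta_{x_0}=D^{-3/2}(\eta_\ell,\hat v)$. We have
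$$(Z,\hat v)=\tfrac12(1-Q(z)).$$
So $\Df_W$ is given by $Q(z)=1$, and $Z=z-\hat x$ on it.

Consider the point $z=ie$ of $\Df_0$, where $e$ is a real vector orthogonal to $\hat v,\hat x$ with $Q(e)=-1$. Its fiber consists of the negative planes $\left<\hat x-a,e\right>$, where $a$ lies in the Euclidean plane $\left<\hat v,\hat x,e\right>^\perp$ and $|a|<1$. In the chart, this is the hemisphere
$$z=a+ise,\qquad|a|^2+s^2=1,\quad s>0 .$$
Under the homotopy $h$ in \eqref{etal}, the hemisphere sweeps out the ball $|a|^2+s^2\leq1$ exactly once. On this ball, we have $Q(z)=|a|^2+s^2$ and $d^3z=\pm i\,da_1\,da_2\,ds$. Therefore the integral of $(\eta_\ell,\hat v)$ over the fiber is
$$\pm\frac14\int_{|a|^2+s^2\leq1}(1-|a|^2-s^2)\,da_1\,da_2\,ds=\pm\frac{2\pi}{15}.\qedhere$$
\end{proof}

We orient the fibers so that this integral is positive. Together with the complex orientation of $\Df_W$, this gives an $H(\Rbb)$-invariant orientation of $\Df_0$.

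\begin{definition}
Let $\varphi$ be the characteristic function of an orbit $K^*h_0^{-1}x_0\subset\Omega(\Af)$, where $h_0\in G^*(\Af)$. Put $K_H=H(\Af)\cap h_0K^*h_0^{-1}$. We denote by $C(\varphi)\in H^2(S^*(\Cbb),\Qbb)$ the Poincar\'e dual of the locally finite cycle
$$H(\Qbb)\backslash\Df_0\times H(\Af)/K_H\to S^*(\Cbb),\qquad[Z,h]\mapsto[Z,hh_0].$$
We extend $C$ linearly to all $K^*$-invariant functions $\varphi:\Omega(\Af)\to\Qbb$ with compact support.
\end{definition}

The following result is a case of the Thom lemma of Kudla and Millson \cite{KM88}. We give the proof, since $\theta_x$ does not have Gaussian decay.

\begin{lm}\label{thom}
The closed form $\Theta(\varphi)(Z,h)=\sum_{x\in\Omega(\Qbb)}\varphi(h^{-1}x)\,\theta_x$ on $S^*(\Cbb)$ represents $\frac{2\pi}{15D^{3/2}}\,C(\varphi)$. In particular, $C$ commutes with the Hecke operators.
\end{lm}
\begin{proof}
We may take $\varphi$ as in the definition. Let $\alpha$ be a closed 2-form with compact support on $S^*(\Cbb)$. Unfolding the sum gives
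$$\int_{S^*(\Cbb)}\Theta(\varphi)\wedge\alpha=\int_Y\theta_{x_0}\wedge\alpha,\qquad Y=H(\Qbb)\backslash\Df_W\times H(\Af)/K_H .$$
The manifold $Y$ is complete and has finitely many components, and the pull-back of $\alpha$ to $Y$ is bounded. Let $Y_0\subset Y$ be the image of $\Df_0\times H(\Af)$, which has finite volume. The invariant measure of $\{y\in\Omega(\Rbb):|y|\leq T\}$ is $O(T^2)$. It follows that $|x_0|_Z^{-3}$ is integrable on $Y$.

As the curvature is nonpositive, the maps in the geodesic retraction of $Y$ onto $Y_0$ do not increase lengths. Hence $\alpha-\operatorname{pr}^*(\alpha|_{Y_0})=d\beta$, where the norm of $\beta$ is bounded by a multiple of the distance to $Y_0$. This distance is $O(1+\log|x_0|_Z)$. So both $\theta_{x_0}\wedge\beta$ and its differential are integrable. By Gaffney's form of Stokes' theorem \cite{Gaf54}, the integral of the differential over a complete manifold is then zero. We may thus replace $\alpha$ by $\operatorname{pr}^*(\alpha|_{Y_0})$, and Lemma \ref{ball} gives the first assertion. The second follows, because $\Theta$ is $G^*(\Af)$-equivariant.
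\end{proof}

Let $\Sigma$ be a finite set of primes that contains the divisors of $2D$, and such that $K^*=K^*_\Sigma\prod_{p\notin\Sigma}G^*(\Zbb_p)$. For $p\notin\Sigma$, we have $L\otimes\Zbb_p=\Zbb_pv\oplus\Lambda_p$, where $\Lambda_p$ is a self-dual lattice in $W\otimes\Qbb_p$. For $j\geq0$, let $u_{p,j}$ be the characteristic function of $\Omega(\Qbb_p)\cap p^{-j}\Lambda_p$. For an integer $n\geq 1$ prime to $\Sigma$, put $u_n=\bigotimes_{p\notin\Sigma}u_{p,\operatorname{ord}_p(n)}$. A superscript $\Sigma$ on an $L$-function means that the Euler factors at $\Sigma$ are omitted.

\begin{prop}\label{series}
Let $\varphi_\Sigma$ be a $K^*_\Sigma$-invariant $\Qbb$-valued function with compact support on $\prod_{p\in\Sigma}\Omega(\Qbb_p)$. There is a class $\xi^*\in H^3_\Mcal(S^*,\Qbb(4))$ such that
\begin{equation}\label{dirichlet}
\reg(\xi^*)=(2\pi i)^3\,\frac{\pi^2\sqrt D}{\zeta^\Sigma(4)}\sum_{n\text{ prime to }\Sigma}\frac{C(\varphi_\Sigma\otimes u_n)}{n^4}.
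\end{equation}
\end{prop}
\begin{proof}
Define $\phi_\Sigma\in\bigotimes_{p\in\Sigma}I_p$ by $\phi_\Sigma(v+x)=\varphi_\Sigma(x)$, and by zero whenever one of the components lies in $W\otimes\Qbb_p$. This function is locally constant because $\varphi_\Sigma$ has compact support. Put $\phi=\phi_\Sigma\otimes\bigotimes_{p\notin\Sigma}\phi_p^0$. By Lemma \ref{generate}, we can write $\phi=\sum_ia_i\,g_i\phi^0$ as a finite sum with $a_i\in\Qbb$.

The class $\sum_ia_i\xi_{g_i}$ is defined at some level contained in $K^*$. By Lemma \ref{xig}, its regulator is represented by $\pm2\pi q(2\pi i)^3R(\phi)$. This form is $K^*$-invariant. So it also represents the regulator of the trace of the class to $S^*$, divided by the degree of the covering.

Only the lines generated by vectors $v+x$ contribute to \eqref{Rphi}. For $p\notin\Sigma$ and $x\in\Omega(\Qbb_p)$, we have
$$\phi_p^0(v+x)=(1-p^{-4})\sum_{j\geq0}p^{-4j}u_{p,j}(x).$$
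Hence $R(\phi)=\zeta^\Sigma(4)^{-1}\sum_nn^{-4}\,\Theta(\varphi_\Sigma\otimes u_n)$. The series converges absolutely and locally uniformly, so it can be paired term by term with compactly supported forms. We now apply Lemma \ref{thom}, and rescale the class by a nonzero rational number.
\end{proof}

\subsection{The Euler product}\label{euler}
For $p\notin\Sigma$, let $T_p$ be the Hecke operator of the double coset of $\operatorname{diag}(p,1)$ in $G^*(\Qbb_p)$. The following identities are a form of Eichler's commutation relation.

\begin{lm}\label{eichler}
We have $T_pu_{p,0}=p\,u_{p,0}+u_{p,1}$, and for $j\geq1$,
$$T_pu_{p,j}=p^2u_{p,j-1}+p(1+\chi(p))\,u_{p,j}+u_{p,j+1}.$$
\end{lm}
\begin{proof}
Write $\Lambda=\Lambda_p$. A \textit{neighbor} of $\Lambda$ is a self-dual lattice $\Lambda'$ such that $\Lambda\cap\Lambda'$ has index $p$ in $\Lambda$. Taking the image of $p\Lambda'$ gives a bijection between the neighbors and the isotropic lines of $\Lambda/p\Lambda$. There are $p^2+1+p(1+\chi(p))$ such lines, and this is also the degree of $T_p$. The element $\operatorname{diag}(p,1)$ acts on $W$ with eigenvalues $p,1,1,p^{-1}$, and takes $\Lambda$ to a neighbor. The stabilizer of $\Lambda$ is $\Qbb_p^\times G^*(\Zbb_p)$. Hence $T_pu_{p,j}(x)$ is the number of neighbors that contain $y=p^jx$. Note that $Q(y)\in\Zbb_p$, and that $Q(y)$ is a unit if and only if $j=0$.

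If $y\in p\Lambda$, then every neighbor contains $y$. If $y\in p^{-1}\Lambda\setminus\Lambda$, then exactly one does. If $y\notin p^{-1}\Lambda$, then none does. If $y\in\Lambda\setminus p\Lambda$, we have to count the isotropic lines orthogonal to the reduction $\bar y$. For $j=0$, they form a conic, which has $p+1$ points. For $j\geq1$, the vector $\bar y$ is isotropic, and the plane $\bar y^\perp/\bar y$ contains $1+\chi(p)$ isotropic lines. The count is then $1+p(1+\chi(p))$. These are the values of the right-hand sides.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The decomposition of $M^-$ is Lemma \ref{decomp}. By linearity, it suffices to prove \eqref{maineq} for $z=e_\Pi[T(g)]$. By Borel's theorem \cite{Bor77}, there is $b\in H^1_\Mcal(\Qbb,\Qbb(3))$ with regulator $(2\pi i)^2\zeta'(-2)$. We obtain $\xi$ by applying Lemma \ref{extend} to $b\cup[T(g)]$.

To construct $\xi^\flat$, put $K^*=G^*(\Af)\cap(\delta g)K(\delta g)^{-1}$, and consider the finite morphism over $\Qbb$
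$$\iota:S^*\to S,\qquad[Z,h]\mapsto[Z,h\delta g].$$
Choose $\Sigma$ as above, and so large that $K$ is maximal, $g$ is integral, and $f$ and $\mu$ are unramified outside $\Sigma$. Let $\varphi_\Sigma$ be the characteristic function of $K^*_\Sigma x_0$. We set
$$z_n=e_\Pi\,\iota_*C(\varphi_\Sigma\otimes u_n)\in M .$$
By Witt's theorem over $\Zbb_p$, the function $\varphi_\Sigma\otimes u_1$ is the characteristic function of $K^*x_0$. By \eqref{D0}, the image under $\iota$ of the corresponding cycle is parametrized by
$$[\delta\cdot(t,\bar t),\ \delta h\delta^{-1}\cdot\delta g]=[(t,\bar t),hg],\qquad t\in\Hcal^\pm,\quad h\in\GL_2(\Af)/(\GL_2(\Af)\cap gKg^{-1}).$$
This is the cycle $c_2(T(g))$. The two orientations of $\Hcal^\pm$ involved are both $\GL_2(\Rbb)$-invariant, so they agree up to one global sign. Therefore
\begin{equation}\label{z1}
z_1=\pm z^\flat .
\end{equation}

Let $p\notin\Sigma$. The double cosets of $\operatorname{diag}(p,1)^{\pm1}$ in $G^*(\Qbb_p)$ and in $G(\Qbb_p)$ have common systems of coset representatives. So $\iota^*$ commutes with $T_p$ and its transpose, and by duality $\iota_*$ commutes with $T_p$. Fix an embedding of $k$ in $\Cbb$, and let $\rho_p$ be the ratio of the two Satake parameters of $f$ at $p$. Since $\mu$ restricts to $\chi\varepsilon^{-1}$, the eigenvalue of $T_p$ on $M$ is $p(\rho_p+2+\rho_p^{-1})$ if $p$ splits in $F$, and $-p(\rho_p+\rho_p^{-1})$ if $p$ is inert. In both cases, it equals
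$$p(1+\chi(p))+b_p,\qquad b_p=\chi(p)\,p\,(\rho_p+\rho_p^{-1}).$$
For $n$ prime to $p$, Lemma \ref{eichler} now gives
$$z_{np}=(b_p+\chi(p)p)\,z_n,\qquad z_{np^{j+1}}=b_p\,z_{np^j}-p^2z_{np^{j-1}}\quad(j\geq1).$$
Hence, as formal power series,
$$\sum_{j\geq0}z_{np^j}Y^j=\frac{1+\chi(p)pY}{1-b_pY+p^2Y^2}\,z_n=\frac{1-p^2Y^2}{(1-\chi(p)pY)(1-b_pY+p^2Y^2)}\,z_n .$$
For $Y=p^{-s}$, the last denominator is the inverse of the Euler factor of $L_{f,\chi}(s)$. We take $s=4$ and multiply over $p\notin\Sigma$. The product converges absolutely because $|\rho_p|=1$, and we get
$$\sum_n\frac{z_n}{n^4}=\frac{L^\Sigma_{f,\chi}(4)}{\zeta^\Sigma(6)}\,z_1 .$$
This holds at every embedding of $k$. Let $\xi^*$ be the class of Proposition \ref{series}. By \eqref{dirichlet} and \eqref{z1},
$$e_\Pi\,\reg(\iota_*\xi^*)=\pm(2\pi i)^3\,\frac{\pi^2\sqrt D\;L^\Sigma_{f,\chi}(4)}{\zeta^\Sigma(4)\,\zeta^\Sigma(6)}\;z^\flat .$$
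We have $\zeta^\Sigma(4)\zeta^\Sigma(6)\in\pi^{10}\Qbb^\times$. The omitted Euler factors of $L_{f,\chi}$ are compatible with conjugation of $\Pi$, and their values at $s=4$ lie in $k^\times$. By Lemma \ref{fe}, the right-hand side is therefore a multiple of $(2\pi i)^3L'_{f,\chi}(-1)z^\flat$ by an element of $k^\times$. We obtain $\xi^\flat$ by applying Lemma \ref{extend} to $\iota_*\xi^*$ and rescaling.

Finally, let $z$ run through a basis of $M_\HZ$. By Lemma \ref{decomp}, the $2m$ classes $(2\pi i)^3z$ and $(2\pi i)^3z^\flat$ form a basis of the $\Pi$-part of $H^2(\bar S(\Cbb),\Qbb(3))^+\otimes k$. In this basis, the regulators of our $2m$ motivic classes have determinant
$$\big(\zeta'(-2)\,L'_{f,\chi}(-1)\big)^m\in(k\otimes\Rbb)^\times .$$
By \eqref{asai}, this is the leading coefficient of $L(\As\Pi,s)^m$ at $s=-1$.
\end{proof}

\section{Application}\label{application}

We finish by deducing Theorem \ref{k3}. Let $D\in\{29,37,41\}$ and $K_0=\GL_2(\hat\Ocal_F)$. The narrow class number of $F$ is one, so the Hilbert modular surface of level $K_0$ has complex points $\SL_2(\Ocal_F)\backslash\Hcal^2$, where $\Hcal$ is the upper half-plane. Hirzebruch and Van de Ven \cite{HV74} proved that it is birational to a $K3$ surface $X$. As the minimal model is unique, $X$ and the birational map are defined over $\Qbb$.

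\begin{proof}[Proof of Theorem \ref{k3}]
The space of cusp forms of weight 2, level $D$ and character $\chi$ has dimension $2\lfloor(D-5)/24\rfloor=2$. Let $f$ be a newform in it. We take $\mu=1$, so that $L_{f,\chi}(s)=L(\Sym^2f,s)$. The lift $\Pi=f_F$ has level one \cite{Nag73}. Since $h^{2,0}(X)=1$, it is the only cuspidal representation of its weight and level, and so $k=\Qbb$.

The form $f$ has no complex multiplication, because no negative fundamental discriminant divides the prime $D\equiv1\pmod4$. By \cite{Rib77}, the symmetric square $\Sym^2V_f$ of its $\ell$-adic representation is irreducible.

Choose a neat normal subgroup $K\subset K_0$, and let $\rho:\bar S\dashrightarrow X$ be the quotient map. The space $M^{K_0}$ has dimension 4, and $M_\HZ^{K_0}$ is spanned by one class $z\neq0$. The class $z^\flat$ is rational, $K_0$-invariant and of type $(2,0)+(0,2)$. Invariant holomorphic 2-forms descend to $X$. Hence $z^\flat=\rho^*u$ for some nonzero class $u$ in $T=H^2(X(\Cbb),\Qbb)_\tr$.

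The Hodge structure $T$ is irreducible, so $\rho^*$ embeds it in $M^{K_0}$. The image does not contain the algebraic class $z$. Thus $T\otimes\Qbb_\ell$ is a Galois subrepresentation of $M^{K_0}\otimes\Qbb_\ell$ of dimension 2 or 3. By (H1), the irreducible constituents of the latter are $\Qbb_\ell(-1)$ and $\Sym^2V_f$. It follows that $\dim T=3$, that the geometric Picard rank is 19, and that
$$L(h^2_\tr(X),s)=L(\Sym^2f,s).$$
By Lemma \ref{decomp}, the anti-invariant part of $M^{K_0}$ is spanned by $z$ and $z^\flat$. Hence $T^-=\Qbb u$, and $\left<\gamma,u\right>\in\Qbb^\times$.

Let $\xi^\flat$ be the class given by Theorem \ref{main}. The closure of the graph of $\rho$ is a correspondence over $\Qbb$, and we have
$$\reg(\rho_*\xi^\flat)=\deg(\rho)\,(2\pi i)^3\,L'(h^2_\tr(X),-1)\cdot u .$$
Applying the transcendental projector of \cite{KMP07} does not change this regulator. Dividing by $\deg(\rho)\left<\gamma,u\right>$ then gives the required class $\xi$. The $L$-value is nonzero by Lemma \ref{fe}.
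\end{proof}

\begin{rmk}
Let $E$ be an elliptic curve over $\Qbb$ without complex multiplication, and $E^\chi$ its twist by the character of a real quadratic field. The Kummer surface of $E\times E^\chi$ has geometric Picard rank 19, and its transcendental $L$-function is $L(\Sym^2E\otimes\chi,s)$. For every such pair, Theorem \ref{main} expresses the derivative at $s=-1$ as a period of the regulator \eqref{reg34} on a Hilbert modular surface. Moving the class to the Kummer surface requires an algebraic correspondence between the two surfaces. The Tate conjecture predicts one, but we do not construct it.
\end{rmk}

\end{document}
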